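\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[english]{babel}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\n}{\mathbf{n}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Vanishing suction control]{Vanishing suction control of the inviscid limit for Navier-Stokes equations without slippage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study viscous incompressible flow past a smooth body in two or three dimensions. The tangential velocity vanishes on the wall, and fluid may be sucked through it. We construct one family of open-loop suction laws, depending only on the body and tending to zero with the viscosity in every $L_p$, $p<\infty$, under which the inviscid limit holds for every smooth initial velocity. The limit is the Euler flow past the impermeable body, and the convergence holds as long as this flow is smooth. No analyticity, symmetry or smallness is assumed. The suction acts in short pulses, and the main step is to show that such pulses stabilize the boundary layer at an arbitrarily small mean suction rate.
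\end{abstract}

\maketitle

\section{Introduction}

This article concerns the control of the boundary layer by suction. A viscous incompressible fluid occupies the exterior $\Omega\subset\R^d$, $d=2,3$, of a smooth body with boundary $\Gamma$, and satisfies
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0 & \text{in }\Omega_T=(0,T)\times\Omega,\\[1mm]
u=a\,\n & \text{on }\Gamma_T=(0,T)\times\Gamma,\\[1mm]
u(0)=u_0 & \text{in }\Omega.
\end{array}\right.
\end{equation}
Here $\nu>0$ is the viscosity, $\n$ is the unit normal pointing into the body, and $a\geq0$ is the suction velocity. We ask how much suction is needed for $u$ to converge, as $\nu\to0$, to the ideal flow past the \emph{impermeable} body,
\begin{equation}\label{E}
\partial_tv+v\cdot\nabla v+\nabla p=0,\qquad \dv v=0,\qquad v\cdot\n|_\Gamma=0,\qquad v(0)=u_0 .
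\end{equation}

For $a=0$ this is the classical inviscid limit problem, which is open for smooth data. Kato \cite{Ka} showed that convergence is equivalent to the vanishing of the energy dissipation. Convergence is known for a short time when the data are analytic near the wall \cite{SC,Ma,KVW}, and for Gevrey perturbations of concave shear layers \cite{GMM}. In general Prandtl's layer can be unstable \cite{Gr} and can break down in finite time \cite{EE}.

Suction has been the standard remedy since Prandtl (see \cite{SG}). It motivates the optimal control problem of Chemetov and Cipriano \cite{CC}, who avoid the strong boundary layer by imposing a Navier slip condition. For that condition they had justified the plane inviscid limit with permeable walls \cite{CC2}. When the whole velocity is prescribed on the permeable wall, the closest results are those of Alekseenko \cite{Al}, Temam and Wang \cite{TW}, and Gie, Hamouda and Temam \cite{GHT}. There the suction is independent of $\nu$, and the limit is an Euler flow through the wall. The energy method of these works needs the suction to dominate the tangential velocity $U$ of the limit flow at the outlet (see also \cite{DSW}). This reflects a real obstacle. Steady suction creates the layer $U(1-e^{-ar/\nu})$, where $r$ is the distance to the wall. Its Reynolds number is $U/a$, and computations show that it is unstable when $U/a$ exceeds about $5\cdot10^4$ \cite{Ho}.

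We prove that the amount of suction can nevertheless tend to zero, if it is applied in pulses. One family $a^\nu\to0$, chosen without knowledge of the flow, forces the convergence of \eqref{NS} to \eqref{E} for all smooth data, on every interval on which $v$ is smooth. In three dimensions the Navier-Stokes solution is strong on that interval.

The mechanism is as follows. Measure time and length in units of $\nu$. In each period $K$, the suction is off for a time $(1-\eps)K$ and on, with a fixed strength, for a time $\eps K$. While it is off, the shear in the layer decays like the inverse square root of time, so a perturbation grows at most by a factor $e^{C\sqrt K}$. Its vorticity stays close to the wall, and the pulse removes it up to a factor $e^{-c(\eps)K}$. For any $\eps>0$, the second factor wins when $K$ is large.

Periodic actuation is familiar in experiments on separation \cite{GW}, but I know of no earlier stability result of this kind. Several of the tools are borrowed. The use of Hardy's inequality for a strongly sucked layer is that of \cite{TW}. Driving vorticity out of the domain is the basis of Coron's return method \cite{Co,CMSZ}. Exponential weights that turn drift into decay go back to Sattinger \cite{Sa}. The combination of a high-order approximate solution with a linear estimate follows \cite{GG}, and boundary layer profiles are written as in \cite{IS}.

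The result does not settle the case $a=0$. The suction tends to zero in $L_p$ for every $p<\infty$, but not in $L_\infty$, and no rate is claimed. The domain is exterior, so that the fluid which is removed need not be injected elsewhere.

Section \ref{sec2} fixes the notation, and Section \ref{sec3} states the results. Section \ref{sec4} treats the Euler equation with weak suction. Section \ref{sec5} studies the pulsed boundary layer, from which an approximate solution is built in Section \ref{sec6}. Section \ref{sec7} contains the stability estimate. The main theorems are proved in Section \ref{sec8}.

\section{General setting}\label{sec2}

Let $\mathcal O\subset\R^d$ be a nonempty bounded open set with $C^\infty$ boundary $\Gamma$, such that $\Omega=\R^d\setminus\overline{\mathcal O}$ is connected. Plane fields are regarded as fields in $\R^3$ independent of $x_3$, so that $\curl$ and $\times$ have their usual meaning. We write $\|\cdot\|$ for the norm of $L_2(\Omega)$, $H^\infty=\bigcap_kH^k(\Omega)$, and $C_b^\infty$ for the functions on $\overline\Omega$ that are bounded with all their derivatives.

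The distance $r(x)$ to $\Gamma$ is smooth in a collar $\mathcal U=\{0\le r\le r_0\}$. Functions on $\Gamma$ are extended to $\mathcal U$ as constants along the normals. We fix a smooth cut-off $0\le\chi(r)\le1$, equal to $1$ near $\Gamma$ and supported in $\{r<r_0\}$. A field in $\mathcal U$ is called normal or tangential if it is parallel or orthogonal to $\nabla r$.

Let $h$ be harmonic in $\Omega$ and zero on $\Gamma$, with $h\to-1$ at infinity if $d=3$, and $h+\log|x|$ bounded at infinity if $d=2$. By Hopf's lemma,
\[
\nabla h=\sigma\n\quad\text{on }\Gamma,\qquad \sigma_0:=\min_\Gamma\sigma>0 .
\]
Moreover $\nabla h\in C_b^\infty$ and $\nabla^2h\in L_2(\Omega)$.

We denote by $H$ and $V$ the closures, in $L_2$ and in $H^1$, of the divergence free fields of $C_c^\infty(\Omega)$, and by $\PP$ the orthogonal projector onto $H$. The following facts are standard (see \cite{BB,So}; the exterior case follows from the bounded one by a cut-off). The projector $\PP$ is bounded on every $H^k$. For $k\geq1$, the norm of $H^k$ is equivalent on $H\cap H^k$ to
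\[
|f|_k=\big(\|f\|^2+\|\curl f\|_{H^{k-1}}^2\big)^{1/2}.
\]
For $w\in V$ we have $\|\curl w\|=\|\nabla w\|$, and the Hardy and Ladyzhenskaya inequalities
\begin{equation}\label{hardy}
\int_{\mathcal U}\frac{|w|^2}{r^2}\,dx\le C_H\|\nabla w\|^2,\qquad
\|w\|_{L_4}\le C\|w\|^{1-d/4}\|\nabla w\|^{d/4}.
\end{equation}

The next lemma bounds the energy of a field whose vorticity is close to the wall.

\begin{lemma}\label{poincare}
There are finitely many divergence free fields $\zeta_i\in C_c^\infty(\Omega)$ such that
\[
\|w\|\le C\|r(1+r)\curl w\|+C\sum_i|(w,\zeta_i)|\qquad\text{for all }w\in V .
\]
\end{lemma}

\begin{proof}
Extend $w$ by zero and write $w=\curl\psi_1$ in $\R^d$, with $\|\nabla\psi_1\|_{L_2(\R^d)}=\|w\|$. For $d=3$ we take the Biot-Savart potential, which lies in $L_6$. For $d=2$ we take the stream function with zero mean on a fixed ball containing $\mathcal O$.

Since $\curl\psi_1=0$ in $\mathcal O$, we have there
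\[
\psi_1=\nabla g+\sum_ic_ik_i,\qquad \|g\|_{H^2(\mathcal O)}+\sum_i|c_i|\le C\|w\|,
\]
with fixed fields $k_i\in C_c^\infty(\R^d)$ that are curl free near $\overline{\mathcal O}$. For $d=3$ they represent a basis of the first cohomology of $\mathcal O$. For $d=2$ they are vertical and locally constant near $\overline{\mathcal O}$, and $g=0$.

Extend $g$ to $H^2(\R^d)$, and put $\psi=\psi_1-\nabla g-\sum c_ik_i$ and $\zeta_i=\curl k_i$. Then $\psi=0$ in $\mathcal O$, and $\psi$ is a limit of fields of $C_c^\infty(\Omega)$ in the Dirichlet norm. Hardy's inequality, near $\Gamma$ and at infinity, gives $\|\psi/(r(1+r))\|\le C\|\nabla\psi\|\le C\|w\|$. The lemma follows from $\|w\|^2=(\curl w,\psi)+\sum c_i(w,\zeta_i)$.
\end{proof}

\section{Formulation of the problem and main results}\label{sec3}

Let $q\in C_b^\infty$ satisfy $\dv q=0$, $\curl q=0$ and $q\cdot\n=0$ on $\Gamma$. Examples are $q=0$ and the potential flow with a given velocity at infinity. Since $q$ is bounded and harmonic, $\nabla q\in L_2(\Omega)$. A \emph{smooth Euler flow} on $[0,T]$ is a solution of \eqref{E} such that $v-q\in C^\infty([0,T];H^\infty)$ for some such $q$. The initial value $v(0)$ need not vanish on $\Gamma$.

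All our controls have the form $a(t,x)=\alpha(t)\sigma(x)$, with $\alpha$ smooth and $\alpha(0)=0$.

\begin{definition}
A strong solution of \eqref{NS} is a field $u$ that satisfies the equations in the sense of distributions, takes the initial and boundary values, and is such that
\[
u-\alpha\nabla h-q\in C([0,T];H)\cap L_2(0,T;H^1(\Omega))\cap L_\infty(0,T;L_4(\Omega)).
\]
\end{definition}

This is a Prodi-Serrin class. A strong solution is unique, by the energy estimate for the difference of two solutions and \eqref{hardy}.

Our first result provides a suction law that works for all flows at once.

\begin{teo}\label{main1}
There are smooth periodic functions $\alpha^\nu\geq0$, depending only on $\Omega$ and $\nu$, with the following properties.

\emph{(i)} The suction $a^\nu=\alpha^\nu\sigma$ tends to zero in $L_p(0,T;C^k(\Gamma))$ as $\nu\to0$, for all finite $p$, $k$ and $T$.

\emph{(ii)} Let $v$ be any smooth Euler flow on any interval $[0,T]$. For small $\nu$, the system \eqref{NS} with $a=a^\nu$ and $u_0=v(0)$ has a strong solution $u^\nu$ on $[0,T]$, and
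\[
\sup_{[0,T]}\|u^\nu-\alpha^\nu\nabla h-v\|\to0,\qquad \nu\int_0^T\|\nabla u^\nu\|^2dt\to0 .
\]
In particular, $u^\nu\to v$ in $L_p(0,T;L_2(\Omega'))$ for every $p<\infty$ and every bounded $\Omega'\subset\Omega$.
\end{teo}

Thus the infimum of a tracking functional of the type considered in \cite{CC},
\[
\frac12\int_0^T\!\!\int_{\Omega'}|u-v|^2dxdt+\frac{\lambda_1}2\int_{\Gamma_T}|a|^2d\gamma dt,
\]
tends to zero with $\nu$, although slip is not allowed. One may also test the momentum equation with divergence free fields that are constant near $\Gamma$ and have bounded support. This shows that the force on the body converges, as a distribution in time, to the force exerted by $v$. For the potential flow, the drag tends to zero.

We deduce Theorem \ref{main1} from a statement about one fixed pattern of pulses.

\begin{definition}
Let $A>0$, $0<\eps\le1/2$, $K\geq8/\eps^2$ and $s_1=(1-\eps)K$. An $(A,\eps,K)$-pulse is a smooth $K$-periodic function $m$ with values in $[0,A]$, such that
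\[
m=0\ \text{ on }[0,s_1],\qquad m=A\ \text{ on }[s_1+1,K-1].
\]
Its mean value is denoted by $\lambda$, so that $0<\lambda\le A\eps$.
\end{definition}

\begin{teo}\label{main2}
There is an integer $k_0$ with the following property. For each $R\geq1$ there exist $A,C,\eps_0>0$, and for each $\eps\le\eps_0$ there exists $K_0$, such that the following holds for every $(A,\eps,K)$-pulse $m$ with $K\geq K_0$ and all $\nu\le\nu_0(\Omega,R,m)$.

Let $v$ be a smooth Euler flow on $[0,T]$ with
\begin{equation}\label{size}
T+\|q\|_{C^{k_0}}+\sup_{[0,T]}\|v-q\|_{H^{k_0}}\le R,
\end{equation}
and let $w_0\in V$ satisfy $\|w_0\|_{H^1}\le\nu^4$. Then \eqref{NS}, with $a=m(t/\nu)\sigma$ and $u_0=v(0)+w_0$, has a strong solution $u$ on $[0,T]$, and
\begin{equation}\label{result}
\sup_{[0,T]}\|u-m(t/\nu)\nabla h-v\|+\nu\int_0^T\|\nabla u\|^2dt\le C\eps .
\end{equation}
\end{teo}

The amplitude $A$ does not depend on $\eps$. For a given flow, the vanishing suction can therefore also be kept uniformly bounded.

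From now on $C$ depends only on $\Omega$ and $R$. The constants $C_\eps,c_\eps>0$ may also depend on $\eps$, \emph{but not on $K$}. The constants $C_m,c>0$ may depend on the whole pulse. No constant depends on $\nu$, which is taken small last. The proof uses finitely many derivatives of $v$, and this determines $k_0$.

\section{Euler equation with suction}\label{sec4}

Away from the wall, the vorticity feels only the mean suction. The averaged equation is
\begin{equation}\label{El}
\partial_tv_\lambda+\PP\big(\curl v_\lambda\times(v_\lambda+\lambda\nabla h)\big)=0,\qquad v_\lambda-q\in H,\qquad v_\lambda(0)=v(0).
\end{equation}
We begin with its linear version. Put $\mathcal X=C^\infty([0,T];H^\infty)$.

\begin{lemma}\label{lineuler}
Let $W,Y\in C^\infty([0,T];C_b^\infty)$, with $\dv W=0$ and $W\cdot\n\geq0$ on $\Gamma$, and let $I\in\mathcal X$. Then
\[
\partial_tf+\PP(\curl f\times W+Y\times f)=\PP I,\qquad f(0)=0,
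\]
has a unique solution $f\in\mathcal X$ with values in $H$. Each seminorm of $f$ is bounded in terms of finitely many seminorms of the data.
\end{lemma}

\begin{proof}
Suppose first that $Y=0$. Extend $W$ and $I$ to $\R^d$ and solve
\[
\partial_t\xi_i+W\cdot\nabla\xi_i+\partial_iW\cdot\xi=I_i,\qquad \xi(0)=0,
\]
by characteristics. The left-hand side equals $\partial_t\xi+\curl\xi\times W+\nabla(W\cdot\xi)$, so $f=\PP(\xi|_\Omega)$ is a solution.

For any solution, $\omega=\curl f$ satisfies $\partial_t\omega+W\cdot\nabla\omega-\omega\cdot\nabla W=\curl I$. In the energy estimate for a derivative $\partial^j\omega$, the boundary term $-\frac12\int_\Gamma(W\cdot\n)|\partial^j\omega|^2$ is nonpositive. Also $\frac d{dt}\|f\|\le\|W\|_{L_\infty}\|\omega\|+\|I\|$. Hence
\[
\tfrac d{dt}|f|_k\le C_k\|W\|_{C^k}|f|_k+C_k\|I\|_{H^k},\qquad k\geq1 .
\]
The map $f\mapsto\PP(Y\times f)$ is bounded on $H^k$, so the general case follows by Picard iteration. Time derivatives are estimated from the equation.
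\end{proof}

\begin{proposition}\label{euler}
For $0\le\lambda\le\lambda_0(\Omega,R)$, the problem \eqref{El} has a solution $v_\lambda\in q+\mathcal X$, and $\sup_{[0,T]}\|v_\lambda-v\|_{H^3}\le C\lambda$.
\end{proposition}

\begin{proof}
Put $f^0=0$. Define $f^{j+1}$ by Lemma \ref{lineuler}, with
\[
W=v+\lambda\nabla h+f^j,\qquad Y=\curl v,\qquad I=-\lambda\curl v\times\nabla h .
\]
Here $W\cdot\n=\lambda\sigma\geq0$. The same energy estimate, with the Moser product inequality and $H^3\subset W^1_\infty$, gives for $k\geq3$
\[
\tfrac d{dt}|f^{j+1}|_k\le C_k(v)\big((1+|f^j|_3)|f^{j+1}|_k+|f^j|_k|f^{j+1}|_3+\lambda\big).
\]
For small $\lambda$, induction gives $|f^j|_3\le C\lambda\le1$ on $[0,T]$, and then a bound in every $H^k$, uniform in $j$. The differences $d^j=f^{j}-f^{j-1}$ satisfy $\frac d{dt}|d^{j+1}|_1\le C(|d^{j+1}|_1+|d^j|_1)$. Hence $f^j$ converges to some $f\in\mathcal X$, and $v_\lambda=v+f$ solves \eqref{El}.
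\end{proof}

Let $M=M(\Omega,R)\geq1$ be a bound for $|v_\lambda|$ on $\Gamma_T$, valid for all $\lambda\le\lambda_0$. We fix
\begin{equation}\label{param}
A=\frac{4MC_H}{\sigma_0},\qquad \theta=\frac{\sigma_0A\eps}{160},\qquad
s_2=s_1+1+\frac{\eps K}4,\qquad s_3=s_2+\frac{\eps K}4 .
\end{equation}
Then $K-1-s_3\geq\eps K/4$. We choose $\eps_0\le1/2$ so that $A\eps\le\lambda_0$ and $4\theta\le1$ for $\eps\le\eps_0$.

\section{Boundary layer equation}\label{sec5}

In the variables $s=t/\nu$ and $z=r/\nu$, the layer is governed by
\[
\mathcal L=\partial_s-\sigma(x)m(s)\partial_z-\partial_z^2,\qquad s,z>0,
\]
where $x\in\mathcal U$ is a parameter. Let $\Theta$ be the bounded solution of
\[
\mathcal L\Theta=0,\qquad \Theta|_{z=0}=1,\qquad \Theta|_{s=0}=0,
\]
and let $G=-\partial_z\Theta$ be its shear. By the maximum principle, $\Theta$ decreases in $z$ from $1$ to $0$. Therefore
\begin{equation}\label{G}
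G\geq0,\qquad\int_0^\infty G\,dz=1,\qquad \mathcal LG=0,\qquad(\partial_zG+\sigma mG)|_{z=0}=0 .
\end{equation}
We define two $K$-periodic functions by
\[
\gamma(s)=\begin{cases}s^{-1/2},&0<s\le K-1,\\ 1,&K-1<s\le K,\end{cases}
\qquad
\beta(s)=\begin{cases}e^{16\theta^2K},&0<s<s_2,\\ 1,&s_2\le s\le K.\end{cases}
\]
Note that $\int_0^K\gamma\,ds\le3\sqrt K$.

\begin{lemma}\label{shear}
The shear satisfies
\begin{align}
G&\le C\gamma(s)+\sigma m(s)e^{-\sigma Az}&&\text{for }s>0,\label{G1}\\
G&\le C\beta(s)e^{-4\theta z}&&\text{for }s\geq1.\label{G2}
\end{align}
\end{lemma}

\begin{proof}
Consider one period, and count $s$ from its beginning. On $(0,s_1]$, $G$ solves the Neumann problem for the heat equation and has unit mass. Thus $G\le(\pi s)^{-1/2}$, and $\sup_zG$ does not increase.

Put $\bar\mu=A\max\sigma$. The function $e^{4\bar\mu^2s}(1+e^{-2\bar\mu z})$ is a supersolution of the boundary value problem in \eqref{G}. Hence $\sup_zG$ grows at most by a factor $C$ on each of the intervals $[s_1,s_1+1]$ and $[K-1,K]$. In particular, $G_1:=G|_{s=s_1+1}\le CK^{-1/2}$.

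On $[s_1+1,K-1]$ the drift $\mu=\sigma A$ is constant. With $\tau=s-s_1-1$, the classical reflection formula reads
\[
\Theta(s,z)=\int_0^\infty\big[Q(z-\xi+\mu\tau)+e^{-\mu z}Q(z+\xi-\mu\tau)\big]G_1(\xi)\,d\xi,
\]
where $Q(y)=(4\pi\tau)^{-1/2}\int_y^\infty e^{-\eta^2/4\tau}d\eta$. Indeed, the bracket solves the equation, equals $1$ at $z=0$, and tends to $1_{\{\xi>z\}}$ as $\tau\to0$. Differentiation in $z$ gives $G\le2\sup G_1+\mu e^{-\mu z}$. This proves \eqref{G1}, and also $G\le C$ at all times $s\geq1$.

For $s\le1$ in the first period, $G=(\pi s)^{-1/2}e^{-z^2/4s}$. So $G\le C$ on the line $z=1$ at all times, and $G$ vanishes initially for $z\geq1$. Put $\kappa=4\theta$ and
\[
\beta_0(s)=\sup_{0\le s'\le s}\exp\int_{s'}^s(\kappa^2-\kappa\sigma_0m).
\]
Then $\beta_0\geq1$ and $\beta_0'\geq(\kappa^2-\kappa\sigma m)\beta_0$. Comparison in $\{z\geq1\}$ gives $G\le C\beta_0e^{-\kappa z}$ there.

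By \eqref{param}, $\kappa\sigma_0A(s_2-s_1-1)\geq\kappa^2K$. The integral over a full period is therefore nonpositive, so only $s-s'\le K$ matters, and $\beta_0\le e^{\kappa^2K}$. Now let $s\in[s_2,K]$ modulo $K$. If $[s',s]$ contains $[s_1+1,s_2]$, the integral is nonpositive. Otherwise $[s',s]\subset[s_1+1,K]$, and the integral is at most $\kappa^2\le1$. Hence $\beta_0\le e\beta$, which proves \eqref{G2}.
\end{proof}

For the higher order terms we need classes of profiles that become periodic in $s$. Put
\[
\vartheta(s)=\min(1,\sqrt s),\qquad \delta f(s)=f(s+K)-f(s).
\]
A \emph{profile} is a function $f(t,s,x,z)$ that is smooth for $t\in[0,T]$, $s>0$, $x\in\overline\Omega$, $z\geq0$, and vanishes for $x\notin\operatorname{supp}\chi$.

We write $f\in\mathcal R$ if $f$ and each of its derivatives in $(t,x)$ satisfy a bound
\[
|f|+e^{cs}|\delta f|\le C_m\vartheta(s)^{-1}e^{-cz}.
\]
We write $f\in\mathcal P$ if these bounds hold without the factor $\vartheta^{-1}$, and $\partial_zf\in\mathcal R$. Both classes are stable under multiplication by $z$ or by $m$, and under $f\mapsto\int_z^\infty f$. Moreover $\mathcal P\cdot\mathcal R\subset\mathcal R$.

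A boundary value $g(t,s,x)$, $x\in\Gamma$, is \emph{admissible} if $\chi ge^{-z}\in\mathcal P$ and $\chi\,\partial_sg\,e^{-z}\in\mathcal R$.

\begin{lemma}\label{layer}
If $f\in\mathcal R$ and $g$ is admissible, the problem
\[
\mathcal LB=f,\qquad B|_{z=0}=\chi g,\qquad B|_{s=0}=0
\]
has a solution $B\in\mathcal P$. For $s\le1$ it satisfies $|\partial_zB|\le C_m(s^{-1/2}e^{-z^2/4s}+e^{-cz})$.
\end{lemma}

\begin{proof}
After subtracting $\chi ge^{-z}$, we have a zero boundary value, a source in $\mathcal R$, and an initial value proportional to $e^{-z}$. Let $\mathcal E(s,s')$ be the evolution operator of this Dirichlet problem, and put $\|f\|_\kappa=\sup_ze^{\kappa z}|f|$, with $0<\kappa<\sigma_0\lambda$ small.

Comparison with the solution $e^{-\kappa z}\exp\int_{s'}^s(\kappa^2-\kappa\sigma m)$ gives exponential decay in this norm. On intervals of length at most $1$, Duhamel's formula with the Dirichlet heat kernel gives the usual gradient estimate. Together they yield
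\[
\|\mathcal E(s,s')f\|_\kappa+\vartheta(s-s')\|\partial_z\mathcal E(s,s')f\|_\kappa\le C_me^{-c(s-s')}\|f\|_\kappa .
\]
The bounds for $B$ and $\partial_zB$ follow from Duhamel's formula. The contribution of the source to $\partial_zB$ is bounded, because $\int_0^s(s-s')^{-1/2}s'^{-1/2}ds'=\pi$. For $s\le1$ the contribution of the initial value is given by the heat kernel, which proves the last assertion.

Since $\mathcal L$ is periodic, $\delta B$ solves the same problem with data $\delta f$ and $\delta g$, which decay exponentially in $s$, and with initial value $B|_{s=K}$. So $\delta B$ decays exponentially too. Differentiation in $(t,x)$ adds only sources of the form $(\partial_x^j\sigma)\,m\,\partial_z\tilde B$, where $\tilde B$ is a derivative of lower order. Induction completes the proof.
\end{proof}

\section{Approximate solution}\label{sec6}

From now on, functions of $s$ and $z$ are evaluated at $s=t/\nu$ and $z=r(x)/\nu$. The leading term of the layer is
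\[
B_0=-\chi\,\Theta\,v_\lambda|_\Gamma .
\]

\begin{proposition}\label{approx}
There is a divergence free field $b=m\nabla h+v_\lambda+B_0+\tilde b$, with $b(0)=v(0)$ and $b=m\sigma\n$ on $\Gamma_T$, such that
\[
\partial_tb+b\cdot\nabla b-\nu\Delta b+\nabla\pi=F_b
\]
for some $\pi$, and
\begin{equation}\label{bb}
\begin{gathered}
\|\tilde b(t)\|_{L_2\cap L_\infty}\le C_m\nu,\qquad \|\nabla \tilde b(t)\|_{L_\infty}\le C_m\vartheta^{-1},\\
\|\nabla \tilde b\|_{L_2(\Omega_T)}\le C_m,\qquad \|F_b(t)\|\le C_m\nu^4\vartheta^{-1}.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
For $b=m\nabla h+y$ the boundary condition becomes $y|_\Gamma=0$. Up to a gradient, the left-hand side of the equation is
\[
\mathcal N(y)=\partial_ty+\curl y\times(y+m\nabla h)-\nu\Delta y .
\]
Let $\mathcal I$ be the class of continuous maps $s\mapsto I(s)\in\mathcal X$, $s\geq0$, smooth for $s>0$, such that in each seminorm $I$ is bounded and $\delta I$ decays exponentially. Such a map converges exponentially to a periodic one, whose mean value we denote by $\bar I$. Then $\int_0^s(I-\bar I)\in\mathcal I$.

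We construct fields $y^k$, $k=0,\dots,5$. Each is the sum of $q$ and a polynomial in $\nu$ with coefficients in $\mathcal I+\mathcal P$. For $k\geq1$ its part of order zero is $v_\lambda+B_0$. We require
\begin{equation}\label{ind}
\begin{gathered}
\dv y^k=0,\qquad y^k(0)=v(0),\qquad y^k|_\Gamma=\nu^kg_k,\\
\mathcal N(y^k)=\text{gradient}+\sum_{j\geq k}\big(\nu^jI_j+\nu^{j-1}R_j\big).
\end{gathered}
\end{equation}
Here the sum is finite, $I_j\in\mathcal I$, $R_j\in\mathcal R$, and $g_k$ is tangential and admissible. For $k\geq1$ we also require $g_k|_{s=0}=0$.

We start from $y^0=v_\lambda$. For it, $R_0=0$ and $I_0=(m-\lambda)\curl v_\lambda\times\nabla h$, so that $\bar I_0=0$.

In passing from $k$ to $k+1$ we use two facts. First, a profile $B$ satisfies $\curl B=\nu^{-1}\nabla r\times\partial_zB+\curl_xB$, and
\begin{equation}\label{cross}
(\nabla r\times\partial_zB)\times W=(W\cdot\nabla r)\,\partial_zB-(W\cdot\partial_zB)\nabla r .
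\end{equation}
Second, if a smooth function $\phi$ vanishes on $\Gamma$, then
\begin{equation}\label{gain}
\phi\,\partial_zB=\nu\,(\phi/r)\,z\partial_zB .
\end{equation}

\emph{Step 1: the interior error.} By Lemma \ref{lineuler}, solve
\[
\partial_tf+\PP\big(\curl f\times(v_\lambda+\lambda\nabla h)+\curl v_\lambda\times f\big)=-\PP\bar I_k,\qquad f(0)=0 .
\]
For $k=0$ this gives $f=0$. Put
\[
\tilde f=-\PP\int_0^s\big(I_k-\bar I_k+(m-\lambda)\curl f\times\nabla h\big)\,ds'\in\mathcal I,
\]
and add $\nu^kf+\nu^{k+1}\tilde f$ to $y^k$. The interior error of order $\nu^k$ becomes a gradient. The only new layer term of order $\nu^{k-1}$ is $(\nabla r\times\partial_zB_0)\times f$. Since $f\cdot\nabla r=0$ on $\Gamma$, \eqref{cross} and \eqref{gain} show that it changes $R_k$ only by a normal field.

\emph{Step 2: the tangential error and the boundary value.} Let $R_k^{\rm tan}$ be the tangential part of $R_k$. By Lemma \ref{layer} there is a tangential $B\in\mathcal P$ with
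\[
\mathcal LB=-R_k^{\rm tan},\qquad B|_{z=0}=-\chi(g_k+f|_\Gamma),\qquad B|_{s=0}=0 .
\]
For $k=0$ this is $B_0$. Put $\Psi=\nabla r\times\int_z^\infty B\,dz'$ and $\Psi_0=\Psi|_{z=0}$. Then $\Psi\in\mathcal P$ and $\partial_z^2\Psi\in\mathcal R$. The equation for $B$ shows that $\partial_s\Psi\in\mathcal R$. We add the divergence free field
\[
\nu^{k+1}\big(\curl\Psi-(1-\PP)\curl\Psi_0\big)=\nu^kB+\nu^{k+1}\curl_x\Psi-\nu^{k+1}(1-\PP)\curl\Psi_0,
\]
and call the result $y^{k+1}$.

All the corrections vanish at $t=0$. The new boundary value is $\nu^{k+1}g_{k+1}$, where
\[
g_{k+1}=(\tilde f+\PP\curl\Psi_0)|_\Gamma .
\]
It is tangential and admissible, and it vanishes at $s=0$.

The field $(1-\PP)\curl\Psi_0$ is a gradient, so its time derivative creates no error. The new layer terms of order $\nu^{k-1}$ are
\[
\partial_sB-\partial_z^2B+(\nabla r\times\partial_zB)\times(v_\lambda+m\nabla h+B_0)+(\nabla r\times\partial_zB_0)\times B,
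\]
the last one being absent for $k=0$. The fields $B$ and $B_0$ are tangential, and the functions $v_\lambda\cdot\nabla r$ and $\nabla h\cdot\nabla r+\sigma$ vanish on $\Gamma$. By \eqref{cross} and \eqref{gain}, these terms equal $\mathcal LB$, plus a normal field, plus $\nu$ times an element of $\mathcal R$. All other new terms have the form allowed in \eqref{ind} for $k+1$.

\emph{Step 3: the normal error.} What remains at order $\nu^{k-1}$ is $\varrho\nabla r$, with $\varrho\in\mathcal R$. We write
\[
\nu^{k-1}\varrho\nabla r=-\nabla\Big(\nu^k\int_z^\infty\varrho\Big)+\nu^k\nabla_x\int_z^\infty\varrho ,
\]
which completes the induction.

Finally, put
\[
b=m\nabla h+y^5-\nu^5\curl(\chi r\,g_5\times\nabla r).
\]
The last term cancels the boundary value of $y^5$, vanishes at $t=0$, and creates an error bounded by $C_m\nu^4\vartheta^{-1}$. The estimates \eqref{bb} follow from the definitions of the classes. For the third one we also use the last assertion of Lemma \ref{layer}.
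\end{proof}

Put $\mathbf k=\nu^{-1}\partial_zB_0$, and set $G=0$ for $x\notin\mathcal U$. For $t\geq\nu$ and small $\nu$, Proposition \ref{approx} gives
\begin{equation}\label{split}
\begin{gathered}
w\cdot\nabla b=(w\cdot\nabla r)\,\mathbf k+\mathsf Mw,\qquad \curl b=\nabla r\times\mathbf k+\mathbf c,\\
\nu|\mathbf k|\le MG,\qquad |\mathsf M|+|\mathbf c|\le C_m,
\end{gathered}
\end{equation}
with a matrix field $\mathsf M$ and a vector field $\mathbf c$. It also gives
\begin{equation}\label{drift}
|b|\le C\quad\text{in }\Omega,\qquad b\cdot\nabla r\le-\sigma_0m+Cr+C_m\nu\quad\text{in }\mathcal U .
\end{equation}

\section{Linearized state equation}\label{sec7}

We consider the system
\begin{equation}\label{lin}
\left\{
\begin{array}{l}
\partial_tw+b\cdot\nabla w+w\cdot\nabla b-\nu\Delta w+\nabla\pi=F+\dv\mathsf T,\qquad\dv w=0,\\[1mm]
w|_\Gamma=0,\qquad w(0)=w_0\in H .
\end{array}\right.
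\end{equation}
Since $b$ is bounded, it has a unique solution in $C([0,T];H)\cap L_2(0,T;V)$. On a time interval $J$ we use the norm
\[
X_J(w)=\sup_J\|w\|+\Big(\nu\int_J\|\nabla w\|^2dt\Big)^{1/2}.
\]
The gradient of $b$ is of order $1/\nu$, so the plain energy estimate loses a factor $e^{c/\nu}$. The next proposition removes this loss.

\begin{proposition}\label{stab}
For each $\eps\le\eps_0$ there is $K_0$ such that, for $K\geq K_0$ and small $\nu$,
\[
X_{[0,T]}(w)\le C_m\big(\|w_0\|+\|F\|_{L_1(0,T;L_2)}+\nu^{-1/2}\|\mathsf T\|_{L_2(\Omega_T)}\big).
\]
\end{proposition}

\begin{proof}
On $[0,K\nu]$ the energy estimate suffices, because $\int_0^{K\nu}\|\nabla b\|_{L_\infty}dt\le C_m$. With the constant $C$ of \eqref{drift}, put
\[
r_1=\min\Big(\frac{r_0}2,\frac\theta{4C}\Big),\qquad \Lambda=2C+\sigma_0A+12 .
\]
It is enough to prove the estimate on an interval $J$ of length at most $r_1/\Lambda$ whose left end $t_*$ is a positive multiple of $K\nu$. Indeed, the number of such intervals needed to cover $[K\nu,T]$ is bounded independently of $\nu$.

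\emph{Step 1: decomposition.} On $J$ we solve the linear system
\begin{align}
\partial_tw_1+b\cdot\nabla w_1-\nu\Delta w_1+\nabla\pi_1&=F+\dv\mathsf T-\mathsf Mw_1-\mathbf c\times w_2,\label{w1}\\
\partial_tw_2+\curl w_2\times b-\nu\Delta w_2+\nabla\pi_2&=-\mathbf f,\label{w2}
\end{align}
where
\[
\mathbf f=(w_1\cdot\nabla r)\mathbf k+(\nabla r\times\mathbf k)\times w_2 .
\]
Both fields are divergence free and vanish on $\Gamma$, and $w_1(t_*)=w(t_*)$, $w_2(t_*)=0$. By \eqref{split} and the identity
\[
b\cdot\nabla w_2+w_2\cdot\nabla b=\curl w_2\times b+\curl b\times w_2+\nabla(b\cdot w_2),
\]
we have $w=w_1+w_2$. The transport term in \eqref{w1} does not contribute to the energy, so
\begin{equation}\label{X1}
X_J(w_1)\le C_m\big(\|w(t_*)\|+\|F\|_{L_1(J;L_2)}+\nu^{-1/2}\|\mathsf T\|_{L_2(J;L_2)}+\|w_2\|_{L_1(J;L_2)}\big).
\end{equation}
The vorticity of $w_2$ is created only in the layer. We shall deduce from this that
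\begin{equation}\label{X2}
X_J(w_2)^2+\frac1\nu\int_J\|w_2\|^2dt\le C_m\,\nu\int_J\|\nabla w_1\|^2dt .
\end{equation}
The last term of \eqref{X1} is then at most $C_m\sqrt\nu\,X_J(w_1)$. It is absorbed for small $\nu$, and the proposition follows.

\emph{Step 2: the energy of $w_2$.} A prime denotes $d/ds=\nu\,d/dt$. Put
\[
E=\|w_2\|^2,\qquad D=\nu^2\|\nabla w_2\|^2,\qquad S=\nu^2\|\nabla w_1\|^2 .
\]
Since $(\curl w_2\times b,w_2)=(w_2\cdot\nabla b,w_2)$, \eqref{w2} and \eqref{split} give
\[
\tfrac12E'+D\le C_m\nu E+M\int G|w_2|^2dx+M\int G|w_1||w_2|\,dx .
\]
We have $\sigma Ae^{-\sigma Az}\le(\sigma_0Az^2)^{-1}$. By \eqref{G1}, \eqref{hardy} and the choice of $A$, the second term on the right is at most $C\gamma E+D/4$. By \eqref{G2}, $z^2G\le C_m$, so the third term is at most $D/4+C_mS$. Also $C_m\nu\le K^{-1/2}\le\gamma$ for small $\nu$. Hence
\begin{equation}\label{ode1}
E'+D\le C\gamma E+C_mS .
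\end{equation}

\emph{Step 3: the vorticity away from the wall.} The field $\omega=\curl w_2$ satisfies
\[
\partial_t\omega+b\cdot\nabla\omega-\omega\cdot\nabla b-\nu\Delta\omega=-\curl\mathbf f,\qquad \nu|\mathbf f|\le MG(|w_1|+|w_2|).
\]
Let $\eta(z)=\min(1,(z-1)_+)$, and define
\[
\varphi=\max\big(r,\;2r-r_1-\Lambda(t-t_*)\big),\qquad \rho=\eta(z)e^{\theta\varphi/\nu},\qquad N=\nu^2\|\rho\omega\|^2 .
\]
The weight is locally Lipschitz and vanishes near $\Gamma$. It satisfies $\rho^2\le e^{4\theta z}$ everywhere, and $\rho\geq e^{\theta z}$ for $z\geq2$.

Multiply the equation by $\rho^2\omega$ and integrate by parts. No boundary terms occur. After absorbing the terms with $\rho\nabla\omega$ into the viscous term, we find
\begin{equation}\label{wv}
\tfrac12N'\le\nu^2\int\Big[\nu\rho(\partial_t+b\cdot\nabla)\rho+3\nu^2|\nabla\rho|^2+(C_m\nu+MG)\rho^2\Big]|\omega|^2dx+2\nu^2\|\rho\mathbf f\|^2 .
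\end{equation}
To justify this, note that $w_2\in L_2(J;H^2)\cap H^1(J;L_2)$ by the regularity theory of the Stokes system \cite{So}. One first replaces $\varphi$ by $\min(\varphi,n)$. Gronwall's inequality bounds the resulting quantities uniformly in $n$, and one lets $n\to\infty$.

By \eqref{G2}, $\rho^2G\le C\beta$ and $z^2\rho^2G^2\le C_\eps\beta^2$. With \eqref{hardy}, the terms of \eqref{wv} that contain $G$ or $\mathbf f$ are therefore at most $C_\eps\beta^2(D+S)$. The other terms contribute at most $CD$ in the strip $1\le z\le2$.

For $z\geq2$ there are two regions. Where $\varphi=r$, we have $r\le2r_1$. By \eqref{drift}, the other terms of the bracket are then bounded by
\[
\big[\theta(-\sigma_0m+\theta/2)+3\theta^2+C_m\nu\big]\rho^2 .
\]
Where $\varphi>r$, they are bounded by
\[
\big[\theta(-\Lambda+2|b|)+12\theta^2+C_m\nu\big]\rho^2\le\big[-\theta\sigma_0A+C_m\nu\big]\rho^2 .
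\]
For small $\nu$, both bounds are at most $(4\theta^2-\theta\sigma_0m)\rho^2$. Hence
\begin{equation}\label{ode2}
N'\le(8\theta^2-2\theta\sigma_0m)N+C_\eps\beta^2(D+S).
\end{equation}

\emph{Step 4: the energy is controlled by the vorticity.} Since $r(1+r)\le C_\eps\nu(1+\rho)$, Lemma \ref{poincare} gives
\begin{equation}\label{ode3}
E\le C_\eps(D+N+L),\qquad L=\sum_i(w_2,\zeta_i)^2 .
\end{equation}
The term $L$ is negligible. Indeed,
\[
\tfrac d{dt}(w_2,\zeta_i)=-(\omega\times b+\mathbf f,\zeta_i)-\nu(\omega,\curl\zeta_i).
\]
On the support of $\zeta_i$, both $\rho^{-1}$ and $G$ are at most $C_me^{-c/\nu}$. As $w_2(t_*)=0$, it follows for small $\nu$ that
\begin{equation}\label{L}
\int L\,ds\le\nu\int(N+D+S)\,ds,
\end{equation}
where the integrals are taken over $J/\nu$.

\emph{Step 5: contraction over one period.} Put $Z=E+N$. Consider a period contained in $J/\nu$, and count $s$ from its beginning. Let $\Sigma$ denote any quantity bounded by $C_m\int_0^K(S+L)\,ds$.

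Since $\int_0^K\gamma\le3\sqrt K$, \eqref{ode1} gives
\begin{equation}\label{growth}
\sup_{[0,K]}E+\int_0^KD\,ds\le Ce^{C\sqrt K}E(0)+\Sigma .
\end{equation}
From \eqref{ode2} and $\beta^2\le e^{32\theta^2K}$ we then obtain
\[
N(s_2)\le C_\eps e^{40\theta^2K+C\sqrt K}Z(0)+\Sigma .
\]
On $[s_2,K-1]$ we have $m=A$ and $\beta=1$. As $8\theta\le\sigma_0A$, there
\begin{equation}\label{ode4}
N'\le-\theta\sigma_0AN+C_\eps(D+S).
\end{equation}
By \eqref{param}, $\theta\sigma_0A(s_3-s_2)=40\theta^2K$. So \eqref{growth} and \eqref{ode4} give
\begin{equation}\label{Z3}
Z(s_3)\le C_\eps e^{C\sqrt K}Z(0)+\Sigma .
\end{equation}

On $[s_3,K-1]$ consider $Y=E+N/(2C_\eps)$, with the constant $C_\eps$ of \eqref{ode4}. From \eqref{ode1} and \eqref{ode4},
\[
Y'\le C\gamma E-c_\eps(D+N)+C_mS .
\]
By \eqref{ode3}, with a smaller $c_\eps$,
\[
Y'\le(C\gamma-c_\eps)Y+C_m(S+L).
\]
This interval has length at least $\eps K/4$. On the remaining interval $[K-1,K]$, \eqref{ode1} and \eqref{ode2} give $Z(K)\le C_\eps Z(K-1)+\Sigma$. Combining these facts with \eqref{Z3}, we arrive at
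\[
Z(K)\le C_\eps\exp\big(C\sqrt K-c_\eps\eps K/4\big)\,Z(0)+\Sigma .
\]
The constants $C$, $C_\eps$ and $c_\eps$ do not depend on $K$. We choose $K_0$ so that the factor in front of $Z(0)$ is at most $1/2$ for $K\geq K_0$.

Within each period, including a last incomplete one, \eqref{ode1} and \eqref{ode2} bound $\sup Z+\int D\,ds$ by $C_m(Z(0)+\int S\,ds)$. Since $Z=0$ at $t_*$, summation over the periods yields
\[
\sup Z+\int(Z+D)\,ds\le C_m\int(S+L)\,ds
\]
on $J/\nu$. By \eqref{L}, the term $L$ can be dropped for small $\nu$. As $ds=dt/\nu$, this proves \eqref{X2}.
\end{proof}

\section{Proof of the main results}\label{sec8}

\subsection{Proof of Theorem \ref{main2}}

Let $A$ and $\eps_0$ be as in Section \ref{sec4}, and $K_0$ as in Proposition \ref{stab}. We look for $u=b+w$. Then $w$ must solve \eqref{lin} with $F=-F_b$ and $\mathsf T=-w\otimes w$.

First let $\mathsf T\in L_\infty(0,T;L_2)$ be given, and let $w$ solve \eqref{lin} with $F=-F_b$. By \eqref{bb} and Proposition \ref{stab},
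\begin{equation}\label{Xw}
X_{[0,T]}(w)\le C_m\big(\nu^4+\nu^{-1/2}\sup\|\mathsf T\|\big).
\end{equation}
Let $\mathcal A$ be the Stokes operator on $H$. The spectral theorem and \eqref{hardy} give, for $0<\tau\le1$,
\[
\|e^{-\tau\mathcal A}\PP f\|_{L_4}\le C\tau^{-3/8}\|f\|,\qquad
\|e^{-\tau\mathcal A}\PP\dv\mathsf T\|_{L_4}\le C\tau^{-7/8}\|\mathsf T\| .
\]
Write the transport terms as $\dv(b\otimes w+w\otimes b)$, and apply Duhamel's formula for $e^{-\nu t\mathcal A}$. Since $b$ is bounded, we get
\begin{align*}
\sup\|w\|_{L_4}&\le C_m\big(\nu^{4-3/8}+\nu^{-7/8}(\sup\|w\|+\sup\|\mathsf T\|)\big)\\
&\le C_m\big(\nu^3+\nu^{-3/2}\sup\|\mathsf T\|\big).
\end{align*}
The same estimate, without the term $\nu^3$, holds for differences of solutions.

Now take $\mathsf T=-\hat w\otimes\hat w$, with $\hat w$ in the ball of radius $\nu^2$ of $L_\infty(0,T;L_4)$. The map $\hat w\mapsto w$ takes values of norm at most $C_m\nu^{5/2}$, and its Lipschitz constant is at most $C_m\nu^{1/2}$. For small $\nu$ it has a fixed point $w$. Then $u=b+w$ is a strong solution of \eqref{NS}, and $X_{[0,T]}(w)\le C_m\nu^{7/2}$ by \eqref{Xw}.

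We have $\|B_0\|\le C_m\sqrt\nu$. Propositions \ref{euler} and \ref{approx} therefore give
\[
\sup_{[0,T]}\|u-m\nabla h-v\|\le C\lambda+C_m\sqrt\nu .
\]
The only part of $\nabla u$ that is not bounded by $C_m$ in $L_2(\Omega_T)$ is $\mathbf k\otimes\nabla r$. By \eqref{G} and \eqref{G1},
\[
\nu\|\mathbf k\|^2\le C\sup_{x\in\Gamma}\int_0^\infty G^2dz\le C(\gamma+m).
\]
Integration in time gives
\[
\nu\int_0^T\|\nabla u\|^2dt\le C(K^{-1/2}+\lambda)+C_m\nu .
\]
Since $\lambda\le A\eps$ and $K^{-1/2}\le\eps$, this proves \eqref{result} for small $\nu$. \qed

\subsection{Proof of Theorem \ref{main1}}

For $j=1,2,\dots$, apply Theorem \ref{main2} with $R=j$, and denote its constants by $A_j$ and $C_j$. Choose an admissible $\eps_j$ so small that
\[
C_j\eps_j\le1/j,\qquad (1+A_j)^j\eps_j\le1/j .
\]
Fix a corresponding pulse $m_j$, and numbers $\nu_j\le\nu_0(\Omega,j,m_j)$ that decrease strictly to zero. Put
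\[
\alpha^\nu(t)=m_j(t/\nu)\qquad\text{for }\nu_{j+1}<\nu\le\nu_j,
\]
and $\alpha^\nu=0$ for $\nu>\nu_1$.

The pulse is active only during the last fraction $\eps_j$ of each period. Hence
\[
\int_0^T|\alpha^\nu|^pdt\le TA_j^p\eps_j\le T/j\qquad\text{when }j\geq p,
\]
which proves (i). Every smooth Euler flow satisfies \eqref{size} with $R=j$ for all large $j$. For $\nu\in(\nu_{j+1},\nu_j]$, the right-hand side of \eqref{result} is then at most $1/j$, which proves (ii). \qed

\end{document}
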